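\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dint}{\,\mathrm{d}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\Cov}{Cov}

\title{The Simplex in Sylvester's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moments of the normalized volume of a random polytope in a convex body are conjectured to be largest for simplices. By testing their first variation against concave functions on the facets, we prove that the simplex is a strict local maximizer in every dimension, for every number of points and every moment of order $p\geq 1$. For random simplices, we prove the conjecture itself in every dimension for all sufficiently large $p$. As an application, we show that the cube is a strict local maximizer of the isotropic constant among symmetric bodies.
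\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $n\geq 2$, and convex bodies in $\R^n$ are compact convex sets with non-empty interior. We write $|\cdot|$ for the volume and $\Delta$ for a regular $n$-simplex with centroid $0$.

For an integer $m\geq n+1$ and a real number $p\geq1$, consider the affine invariant
\begin{equation}\label{eq_S}
S_{m,p}(K)=\frac{1}{|K|^{m+p}}\int_{K^m}|\conv\{x_1,\dots,x_m\}|^p\dint x_1\cdots\dint x_m .
\end{equation}
It is the $p$-th moment of the proportion of $K$ covered by the convex hull of $m$ independent uniform points. Sylvester's problem asks for its extremal bodies. The minimizers are the ellipsoids \cite{bla17,gro73,gro74}. The \emph{simplex conjecture} predicts that the maximizers are the simplices.

In the plane, the conjecture was proved by Blaschke \cite{bla17} for $(m,p)=(3,1)$, by Dalla and Larman \cite{dl91} and Giannopoulos \cite{gia92} for $p=1$, and by Campi, Colesanti and Gronchi \cite{ccg99} in general. These arguments move parallel chords and do not carry over to $n\geq3$; see \cite{mm24} for a recent account. In higher dimensions, there are results for polytopes with $n+2$ vertices \cite{dl91} and necessary conditions for maximizers \cite{ccg99}. B\'ar\'any and Buchta \cite{bb93} obtained the inequality for $p=1$ once $m$ exceeds a threshold that depends on $K$.

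The pair $(m,p)=(n+1,2)$ is special, because
\begin{equation}\label{eq_isotropic}
S_{n+1,2}(K)=\frac{n+1}{n!}\,L_K^{2n},\qquad\text{where } L_K^{2n}=\frac{\det\Cov(K)}{|K|^2}
\end{equation}
defines the isotropic constant $L_K$. Rademacher \cite{rad16} showed that a simplicial maximizer of $L_K$ is a simplex, and a recent preprint \cite{oai26} proves that simplices are its only maximizers. As far as we know, the conjecture has not been established for any other pair $(m,p)$ when $n\geq3$, and the following weaker question has been open as well.

\begin{question}\label{qu_local}
Is the simplex a local maximizer of $S_{m,p}$ among all convex bodies?
\end{question}

The analogous question for Mahler's volume product was answered by Nazarov, Petrov, Ryabogin and Zvavitch \cite{nprz10} for the cube and by Kim and Reisner \cite{kr11} for the simplex. From these works we borrow the plan of first placing the body in a good affine position and then looking for a gain of first order.

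Our starting point is Kipp's description of the infinitesimal perturbations of a polytope \cite[Thm.~1.7]{kip23}. Such a perturbation consists of a concave normal velocity on each facet, together with negative measures on the smaller faces, which arise as limits of concave velocities. First-order optimality is therefore a sign condition on a cone of concave functions \cite[Sect.~7]{kip23}. For $S_{m,p}$ at $\Delta$, the first variation along a velocity $f$ is a positive multiple of the integral of $(h-1)f$ over $\bd\Delta$, where $h$ is a convex function with mean $1$ on each facet. We thus need two convex functions, $h$ and $-f$, to be positively correlated.

No usable formula for $h$ is available in general, and convexity alone is not enough: on the square $[-1,1]^2$, the functions $(x+y)^2$ and $(x-y)^2$ are negatively correlated. We will see that convexity and the symmetry of $h$ together do suffice.

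\begin{definition}
For a convex body $K$, let $\delta(K)=1-|K|/|T|$, where $T$ is a simplex of minimal volume containing $K$.
\end{definition}

The function $\delta$ is continuous and affinely invariant, and it vanishes exactly on simplices. Our first result answers Question \ref{qu_local}.

\begin{theorem}\label{thm_local}
Let $m\geq n+1$ and $p_1\geq1$. There are $c,\delta_0>0$, depending only on $n$, $m$ and $p_1$, such that
\[
S_{m,p}(K)\leq e^{-c\,\delta(K)}\,S_{m,p}(\Delta)
\]
for all $p\in[1,p_1]$ and all convex bodies $K\subset\R^n$ with $\delta(K)\leq\delta_0$.
\end{theorem}

The linear dependence on $\delta(K)$ is optimal, see Remark \ref{rem_optimal}. Our second result is global.

\begin{theorem}\label{thm_global}
For every $n\geq2$ there is a number $p_0$ such that
\[
S_{n+1,p}(K)<S_{n+1,p}(\Delta)
\]
for all $p\geq p_0$ and all convex bodies $K\subset\R^n$ that are not simplices.
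\end{theorem}

For a fixed $K$, this inequality is easy when $p$ is large. The content of the theorem is that $p_0$ does not depend on $K$. Combining both theorems with \cite{oai26}, which is used nowhere else, we obtain the following.

\begin{corollary}\label{cor_open}
Let $m\geq n+1$. The set of all $p\geq1$ for which simplices are the only maximizers of $S_{m,p}$ is relatively open in $[1,\infty)$. For $m=n+1$, it contains a neighborhood of $2$ and a half-line.
\end{corollary}

We do not prove the simplex conjecture in full. In particular, for the classical case $(m,p)=(n+1,1)$ with $n\geq3$, our result is only local.

The paper proceeds as follows. Section \ref{sect_correlation} contains the correlation inequality. In Section \ref{sect_perturbations}, we turn it into an estimate for finite perturbations of a regular polytope. Theorem \ref{thm_local} is proved in Section \ref{sect_local} and Theorem \ref{thm_global} in Section \ref{sect_high}. In Section \ref{sect_applications}, we deduce Corollary \ref{cor_open} and treat symmetric bodies.

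\section{Convex functions on regular polytopes}\label{sect_correlation}

The purpose of this section is to show that a symmetric convex function on a regular polytope is positively correlated with every convex function. Only regular simplices and cubes will be needed later.

Let $F$ be a regular polytope with center $o$. We denote the average over $F$ by $\E_F$, and we call a function on $F$ \emph{symmetric} if it is invariant under the symmetry group of $F$. This group acts transitively on the facets of $F$. Each facet is regular, and its symmetries extend to symmetries of $F$. Since every orbit has barycenter $o$, a symmetric convex function attains its minimum at $o$.

\begin{proposition}\label{prop_correlation}
Let $F$ be a regular polytope of dimension $d\geq1$. Let $g,h\colon F\to\R$ be continuous convex functions with $g(o)=h(o)=0$, and suppose that $h$ is symmetric. Then
\[
\E_F[gh]\geq\Big(1+\frac{1}{d(d+2)}\Big)\,\E_F[g]\;\E_F[h].
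\]
\end{proposition}

We use polar coordinates. A uniform point of $F$ can be written as $o+r(u-o)$, where $u$ is uniform on the relative boundary of $F$, and $r\in[0,1]$ is independent of $u$ with density $d\,r^{d-1}$. We have
\begin{equation}\label{eq_moments_r}
\E r=\frac{d}{d+1}\qquad\text{and}\qquad\frac{\E r^2}{(\E r)^2}=1+\frac1{d(d+2)}.
\end{equation}

\begin{lemma}\label{lemma_ray}
Let $\varphi,\psi\colon[0,1]\to[0,\infty)$ be convex with $\varphi(0)=\psi(0)=0$. Then
\[
\E[\varphi(r)\psi(r)]\geq\frac{\E r^2}{(\E r)^2}\,\E\varphi(r)\;\E\psi(r).
\]
\end{lemma}

\begin{proof}
The functions $\varphi_1=\varphi/r$ and $\psi_1=\psi/r$ are non-negative and non-decreasing. Chebyshev's integral inequality, applied first with the weight $r^2$ and then with the weight $r$, gives
\[
\frac{\E[r^2\varphi_1\psi_1]}{\E r^2}
\geq\frac{\E[r^2\varphi_1]}{\E r^2}\cdot\frac{\E[r^2\psi_1]}{\E r^2}
\geq\frac{\E[r\varphi_1]}{\E r}\cdot\frac{\E[r\psi_1]}{\E r}.\qedhere
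\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_correlation}]
Averaging $g$ over the symmetry group changes neither side of the inequality. Hence we may assume that $g$ is symmetric, so that $g,h\geq0$. For $x\in F$, put
\[
\bar g(x)=\E\,g(o+r(x-o))\qquad\text{and}\qquad\bar h(x)=\E\,h(o+r(x-o)).
\]
These functions are continuous, convex and symmetric. Let $F'$ be a facet of $F$. Since all facets are equivalent, polar coordinates give $\E_{F'}[\bar g]=\E_F[g]$ and $\E_{F'}[\bar h]=\E_F[h]$. Lemma \ref{lemma_ray}, applied on each ray, yields
\[
\E_F[gh]\geq\Big(1+\frac{1}{d(d+2)}\Big)\E_{F'}[\bar g\bar h].
\]
It remains to show that $\bar g$ and $\bar h$ have non-negative covariance on $F'$. For $d=1$ this is trivial, since $F'$ is a point. For $d\geq2$ we use induction. The restrictions of $\bar g$ and $\bar h$ to $F'$ are symmetric convex functions on $F'$. Subtracting their values at the center of $F'$ makes them non-negative and does not affect the covariance. The proposition in dimension $d-1$ now shows that the covariance is non-negative.
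\end{proof}

\section{Finite perturbations of a regular polytope}\label{sect_perturbations}

We now pass from first variations to actual convex bodies. The role of Kipp's concave velocity is played by the negative of the gauge function of the perturbed body. The gauge is convex on every facet, and it also records what happens near the smaller faces, so these need no separate treatment.

Let $P\subset\R^n$ be a regular $n$-polytope with center $0$. In this section, $\E$ denotes the average over $\bd P$. Fix $m\geq2$, $p\geq1$ and a continuous function $W\colon(\R^n)^m\to[0,\infty)$, not identically zero, with the following properties:
\begin{enumerate}[label=(W\arabic*)]
\item $W$ is invariant under permutations of its arguments and under applying a symmetry of $P$ to all of them;
\item $W(tx_1,\dots,tx_m)=t^{np}\,W(x_1,\dots,x_m)$ for $t>0$;
\item $W$ is convex in each argument.
\end{enumerate}
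We set
\[
I(K)=\int_{K^m}W,\qquad S(K)=\frac{I(K)}{|K|^{m+p}},\qquad s=n(m+p),
\]
and
\[
w(x)=\int_{P^{m-1}}W(x,z)\dint z,\qquad h=\frac{w}{\E[w]}.
\]
On each facet $F$ of $P$, the function $h$ is convex and symmetric, and $\E_F[h]=1$. It takes the same value $h_0\in[0,1]$ at all facet centers. We put
\begin{equation}\label{eq_beta}
\beta=\frac{1-h_0}{n^2-1}\in\big[0,\tfrac13\big].
\end{equation}

\begin{definition}\label{def_touching}
A convex body $K\subset P$ is \emph{centrally inscribed} in $P$ if it contains the center of every facet of $P$. In this case $0$ is an interior point of $K$, and we write
\[
\gamma(x)=\min\{t\geq0\mid x\in tK\},\qquad g=(\gamma-1)|_{\bd P},\qquad G=\E[g],\qquad\eta=\max g .
\]
\end{definition}

The function $g$ is non-negative, convex on each facet and zero at the facet centers. We have $\eta=0$ only if $K=P$. The goal of the section is the following estimate.

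\begin{proposition}\label{prop_finite}
Let $K$ be centrally inscribed in $P$. If $(s+1)\eta\leq\beta/2$, then
\[
\frac{S(K)}{S(P)}\leq\exp\Big(-\frac{\beta(m+p)}{2}\Big(1-\frac{|K|}{|P|}\Big)\Big).
\]
\end{proposition}

\begin{lemma}\label{lemma_gauge}
Let $K$ be centrally inscribed in $P$.
\begin{enumerate}[label=(\roman*)]
\item We have $|K|/|P|\geq e^{-nG}$.
\item We have $I(K)/I(P)\leq\E[h\gamma^{-s}]$ and $\E[w]=\frac{m+p}{m}\cdot\frac{I(P)}{|P|}$.
\item We have $\eta\leq C(1-|K|/|P|)^{1/n}$, where $C$ depends only on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
All facets of $P$ have the same distance from $0$. Therefore, every integrable function $\varphi$ satisfies
\[
\int_{\R^n}\varphi(x)\dint x=n|P|\;\E\Big[\int_0^\infty\varphi(ty)\,t^{n-1}\dint t\Big],
\]
where the average is over $y\in\bd P$. In particular, $|K|/|P|=\E[\gamma^{-n}]\geq(1+G)^{-n}$ by Jensen's inequality. This gives (i).

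For (ii), we split $K^m$ according to which point has the largest gauge with respect to $P$. Ties form a null set, and by (W1) the $m$ parts contribute equally. If $x_1$ has the largest gauge, we write $x_1=ty$ with $y\in\bd P$, and $x_i=tz_i$ with $z_i\in P$ for $i\geq2$. The condition $x_1\in K$ means that $t\leq1/\gamma(y)$. Dropping the conditions on the other points and using (W2), we get
\[
I(K)\leq mn|P|\;\E\Big[w(y)\int_0^{1/\gamma(y)}t^{s-1}\dint t\Big]=\frac{m|P|}{m+p}\,\E[w\gamma^{-s}].
\]
For $K=P$ the dropped conditions hold automatically, so there is equality. Both claims of (ii) follow.

For (iii), choose $y\in\bd P$ with $\gamma(y)=1+\eta$ and a linear function $\ell\leq\gamma$ with $\ell(y)=\gamma(y)$. The convex hull of the facet centers lies in $K$ and contains $0$ in its interior. Hence $|\ell|\leq C_0$ on $P$, where $C_0$ depends only on $P$. For $0<t<\eta/(2C_0)$, we have $\ell>1$ on the subset $y+t(P-y)$ of $P$, so this subset misses $K$. It follows that $1-|K|/|P|\geq(\eta/(2C_0))^n$.
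\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_finite}]
We apply Proposition \ref{prop_correlation} on each facet to $g$ and $h-h_0$. Here $d(d+2)=n^2-1$, and averaging over the facets gives
\[
\E[gh]\geq h_0G+\Big(1+\frac1{n^2-1}\Big)(1-h_0)G=(1+\beta)G .
\]
By Taylor's formula and the assumption on $\eta$,
\[
\gamma^{-s}\leq1-sg+\tfrac12s(s+1)g^2\leq1-s(1-\beta/4)g\qquad\text{on }\bd P.
\]
Since $(1-\beta/4)(1+\beta)\geq1+\beta/2$, Lemma \ref{lemma_gauge}(ii) shows that
\[
I(K)/I(P)\leq1-s(1+\beta/2)G\leq e^{-s(1+\beta/2)G}.
\]
Lemma \ref{lemma_gauge}(i) gives $(|K|/|P|)^{m+p}\geq e^{-sG}$. Thus $S(K)/S(P)\leq e^{-s\beta G/2}$. The claim follows because $nG\geq1-e^{-nG}\geq1-|K|/|P|$.
\end{proof}

\section{Local maximality of the simplex}\label{sect_local}

To deduce Theorem \ref{thm_local}, we need to know that every body has a centrally inscribed affine image and that $\beta>0$. With Section \ref{sect_applications} in mind, we treat two settings at once:
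\begin{enumerate}[label=(\Alph*)]
\item $P=\Delta$, $m\geq n+1$ and $W=|\conv\{x_1,\dots,x_m\}|^p$;
\item $P=[-1,1]^n$, $m\geq n$ and $W=|\conv\{\pm x_1,\dots,\pm x_m\}|^p$.
\end{enumerate}
Properties (W1) and (W2) are clear. If finitely many points move with constant speeds along parallel lines, the volume of their convex hull is a convex function of time \cite{rs58}. Since $p\geq1$, this gives (W3) in both settings.

The first lemma is classical, see \cite{kle86}. We include the proof, which hinges one facet.

\begin{lemma}\label{lemma_position}
If $\Delta$ has minimal volume among the simplices containing $K$, then $K$ is centrally inscribed in $\Delta$. The same holds for $[-1,1]^n$ if $K=-K$ and the cube has minimal volume among the origin-symmetric parallelotopes containing $K$.
\end{lemma}

\begin{proof}
Let $F=P\cap\{\ell=1\}$ be a facet, with $\ell$ linear, and suppose that its center $o$ is not in $K$. By separation within the hyperplane $\{\ell=1\}$, there is a linear function $\psi$ with $\psi(o)>0$ and $\psi<0$ on $K\cap F$. By compactness, $\ell+t\psi\leq1$ on $K$ for all small $t>0$. We replace the constraint $\ell\leq1$ of $P$ by this inequality. For the cube, we change the opposite constraint symmetrically. The result is a simplex, respectively a parallelotope, that contains $K$. At $t=0$, the derivative of its volume is a negative multiple of $\E_F[\psi]=\psi(o)$. This contradicts minimality.
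\end{proof}

\begin{lemma}\label{lemma_beta}
In both settings, $\beta$ is a positive continuous function of $p\in[1,\infty)$.
\end{lemma}

\begin{proof}
Continuity is clear. Let $F$ be a facet with center $o$. For $z\in P^{m-1}$, put
\[
D(z)=\E_F[W(\cdot,z)]-W(o,z).
\]
The function $D$ is continuous, and it is non-negative by Jensen's inequality. Its integral over $P^{m-1}$ equals $(1-h_0)\E[w]$, so it suffices to find one point $z$ with $D(z)>0$.

Let $H$ be a hyperplane through $0$ and $o$. Choose $z_2,\dots,z_m\in P\cap H$ that span $H$, affinely in setting (A) and linearly in setting (B). Then $W(x,z)=0$ if and only if $x\in H$. As $o\in H$ and $F\not\subset H$, we obtain $D(z)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
By affine invariance and Lemma \ref{lemma_position}, we may assume that $K$ is centrally inscribed in $\Delta$ and that $\delta(K)=1-|K|/|\Delta|$. By Lemma \ref{lemma_beta}, $\beta$ has a positive minimum $\beta_1$ on $[1,p_1]$. By Lemma \ref{lemma_gauge}(iii), we can choose $\delta_0$ such that $\delta(K)\leq\delta_0$ implies $(n(m+p_1)+1)\eta\leq\beta_1/2$. Proposition \ref{prop_finite} now gives the claim with $c=\beta_1m/2$.
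\end{proof}

\begin{remark}\label{rem_optimal}
For $K\subset\Delta$ we have $I(K)\geq I(\Delta)-m\,|\Delta\setminus K|\max_\Delta w$. Hence $S_{m,p}(K)\geq(1-C\delta(K))S_{m,p}(\Delta)$ for all $K$, with $C=C(n,m,p)$. Near the simplex, the deficit in the conjectured inequality is therefore of exact order $\delta(K)$.
\end{remark}

\section{High moments}\label{sect_high}

This section is devoted to Theorem \ref{thm_global}. We work in setting (A) with $m=N:=n+1$ and abbreviate $S_{N,p}$ to $S_p$. Proposition \ref{prop_finite} only reaches bodies with $\eta$ at most of order $1/p$. We have to replace this range by one that does not shrink as $p$ grows.

\begin{proposition}\label{prop_uniform}
There are $\eta_1>0$ and $p_2\geq1$, depending only on $n$, such that $S_p(K)<S_p(\Delta)$ whenever $p\geq p_2$ and $K$ is centrally inscribed in $\Delta$ with $0<\eta\leq\eta_1$.
\end{proposition}

Let $v_0,\dots,v_n$ be the vertices of $\Delta$ and $\lambda_0,\dots,\lambda_n$ the barycentric coordinates. The facet $F_j=\Delta\cap\{\lambda_j=0\}$ has center $o_j=-v_j/n$. Points $x_0,\dots,x_n\in\Delta$ correspond to the stochastic matrix $X=(\lambda_j(x_i))_{i,j}$, and their convex hull has volume $|\det X|\cdot|\Delta|$. We use the $nN$ off-diagonal entries of $X$ as coordinates and denote their sum by $\tau(X)$.

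For $\theta\in(0,\frac12)$, let $\xi=(\xi_{ij})_{i\neq j}$ be independent exponential random variables of rate $q=(1-\theta)p$. Let $\mathcal E_\theta(K)$ be the event that $\sum_{i\neq j}\xi_{ij}\leq\theta$ and that every row of the stochastic matrix with off-diagonal entries $\xi$ represents a point of $K$. The next lemma is an instance of Laplace's method.

\begin{lemma}\label{lemma_laplace}
Let $\theta\in(0,\frac12)$. There is a number $b=b(n,\theta)>0$ such that, for all sufficiently large $p$ and all convex bodies $K\subset\Delta$,
\[
\frac{I(K)}{I(\Delta)}\leq e^{4nN\theta}\,\Prob(\mathcal E_\theta(K))+(2p)^{nN}e^{-bp}.
\]
Moreover, $S_p(\Delta)\geq(2p)^{-nN}$ for all sufficiently large $p$.
\end{lemma}

\begin{proof}
Let $J(K)$ be the integral of $|\det X|^p$ over the matrices whose rows represent points of $K$, with respect to Lebesgue measure in our coordinates. Then $I(K)/I(\Delta)=J(K)/J(\Delta)$ and $S_p(\Delta)=(n!)^NJ(\Delta)$.

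We have $\det X=1-\tau+O(\tau^2)$ as $\tau\to0$. So there is a number $\rho\in(0,\theta]$ such that
\[
e^{-(1+\theta)\tau}\leq\det X\leq e^{-(1-\theta)\tau}\qquad\text{on } U=\{\tau\leq\rho\}.
\]
The $N!$ images of $U$ under row permutations are disjoint, and they contribute equally to $J(K)$. By Hadamard's inequality, a stochastic matrix has $|\det X|\leq1$, with equality only for permutation matrices. By compactness, $|\det X|\leq e^{-b}$ outside these $N!$ sets, for some $b>0$. The set of all stochastic matrices has measure at most $1$. Hence
\[
J(K)\leq N!\,q^{-nN}\,\Prob(\mathcal E_\theta(K))+e^{-bp},
\]
while for large $p$
\[
J(\Delta)\geq N!\int_Ue^{-(1+\theta)p\tau}\geq N!\,((1+2\theta)p)^{-nN}\geq(2p)^{-nN}.
\]
The lemma follows because $(1+2\theta)/(1-\theta)\leq e^{4\theta}$.
\end{proof}

It remains to estimate the probability. There are two reasons why it can be small. Either $K$ avoids a vertex of $\Delta$ by much more than its average depth $G$, or the convexity of $g$ makes the depth near the vertices larger than $G$ by a definite factor. We fix
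\[
a=\frac1{12n^3}.
\]

\begin{lemma}\label{lemma_probability}
There are $c_0>0$ and $\theta_0\in(0,\frac12)$, depending only on $n$, with the following property. If $0<\theta\leq\theta_0$, $p\geq8nN$, and $K$ is centrally inscribed in $\Delta$ with $p\eta\geq a$, then
\[
\Prob(\mathcal E_\theta(K))\leq e^{-sG-c_0p\eta}.
\]
\end{lemma}

\begin{proof}
Write $\mathcal E=\mathcal E_\theta(K)$, and note that $s=n(N+p)\leq2np$.

\smallskip
\emph{Step 1: one vertex.} Since $g$ is convex on each facet, there is a vertex $v_i$ with $\gamma(v_i)=1+\eta$. Choose a linear function $\ell\leq\gamma$ with $\ell(v_i)=1+\eta$. From $-\Delta/n\subset K$ and $\Delta\subset-n\Delta$ we get $|\ell|\leq n^2$ on $\Delta$. Every $x\in K$ therefore satisfies
\[
1\geq\ell(x)\geq1+\eta-2n^2\sum_{j\neq i}\lambda_j(x).
\]
So $\mathcal E$ implies $\sum_{j\neq i}\xi_{ij}\geq\eta/(2n^2)$. Let $Z$ be a sum of $n$ independent standard exponential variables. Since $q\geq p/2$, we obtain $\Prob(\mathcal E)\leq\Prob(Z\geq p\eta/(4n^2))$.

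The density of $Z$ is log-concave. Hence $t\mapsto-\log\Prob(Z\geq t)$ is convex, and it is zero at $0$ and positive for $t>0$. As $p\eta\geq a$, there is a constant $c_1=c_1(n)\in(0,1]$ with
\[
\Prob(\mathcal E)\leq e^{-c_1p\eta}.
\]
Put $c_2=c_1/(4n)$. If $G\leq c_2\eta$, then $sG\leq c_1p\eta/2$, and thus $\Prob(\mathcal E)\leq e^{-sG-c_1p\eta/2}$. From now on, we assume that
\begin{equation}\label{eq_case}
\eta\leq G/c_2 .
\end{equation}

\smallskip
\emph{Step 2: the depth near the vertices.} Let $\omega=c_2/(2n^2)$. For $i\neq j$, put
\[
y_{ij}=o_j+(1-\omega)(v_i-o_j)\in F_j,
\]
and let $A$ be the mean of the $nN$ numbers $g(y_{ij})$.

For fixed $j$, the points $y_{ij}$ are the vertices of a regular simplex $F_j'\subset F_j$ with center $o_j$. By convexity, the average of $g$ over the relative boundary of $F'_j$ is at most the mean of its values at these vertices. Since $g(o_j)=0$, we also have $g(o_j+r(u-o_j))\leq r\,g(u)$ for $r\in[0,1]$. By \eqref{eq_moments_r} with $d=n-1$, the average of $g$ over $F_j'$ is at most $\frac{n-1}{n}$ times the mean of the vertex values. The set $F_j\setminus F_j'$ makes up a proportion of at most $n\omega$ of $F_j$, and $0\leq g\leq\eta$. Using \eqref{eq_case}, we get
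\[
G\leq\frac{n-1}{n}A+n\omega\eta\leq\frac{n-1}{n}A+\frac{G}{2n},
\]
and consequently
\begin{equation}\label{eq_A}
A\geq\Big(1+\frac1{2n}\Big)G .
\end{equation}

\smallskip
\emph{Step 3: all vertices.} Fix $i\neq j$. Choose a linear function $\ell\leq\gamma$ with $\ell(y_{ij})=\gamma(y_{ij})$, and put $\psi=\ell-(1-N\lambda_j)$. The function $\psi$ is linear. On $F_j$ it satisfies $\psi\leq g\leq\eta$, and $\psi(y_{ij})=g(y_{ij})\geq0$.

All barycentric coordinates of $y_{ij}$ in $F_j$ are at least $\omega/n$. It follows that $|\psi(v_k)|\leq n\eta/\omega$ for $k\neq j$. Since the vertices sum to zero, $|\psi|\leq n^2\eta/\omega$ on $\Delta$. Furthermore, $\psi(o_j)\leq g(o_j)=0$ implies $\psi(v_i)\geq g(y_{ij})$.

Now let $x\in K$ with $\sum_{k\neq i}\lambda_k(x)\leq\theta$. Using $\ell(x)\leq1$ and \eqref{eq_case}, we find
\[
N\lambda_j(x)\geq\psi(x)\geq g(y_{ij})-\frac{2n^2\theta\eta}{\omega}\geq g(y_{ij})-C_1\theta G,\qquad\text{where } C_1=\frac{4n^4}{c_2^2}.
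\]
Thus $\mathcal E$ implies $N\xi_{ij}\geq g(y_{ij})-C_1\theta G$ for all $i\neq j$. We have $\Prob(\xi_{ij}\geq t)\leq e^{-qt}$ for every real $t$. By independence and \eqref{eq_A},
\[
\Prob(\mathcal E)\leq\exp\big(-qn(A-C_1\theta G)\big)\leq\exp\Big(-np(1-\theta)\Big(1+\frac1{2n}-C_1\theta\Big)G\Big).
\]
Choose $\theta_0$ so that $(1-\theta)(1+\frac1{2n}-C_1\theta)\geq1+\frac1{4n}$ for $\theta\leq\theta_0$. Since $p\geq8nN$, we have $sG\leq npG+pG/8$. Hence
\[
\Prob(\mathcal E)\leq e^{-npG-pG/4}\leq e^{-sG-pG/8}\leq e^{-sG-c_2p\eta/8}.
\]
The lemma holds with $c_0=c_2/8$, which is smaller than $c_1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_uniform}]
Fix $\theta\in(0,\theta_0]$ with $4nN\theta\leq c_0a/2$. Let $b$ be given by Lemma \ref{lemma_laplace}, and put $\eta_1=b/(4n)$. Below, all thresholds for $p$ depend only on $n$.

Suppose first that $p\eta\leq a$. If one row of $X$ represents a facet center, then $|\det X|\leq1/n$, because $|\det X|$ is largest when the other rows are unit vectors. Hence $w(o_j)\leq n^{-p}|\Delta|^{N-1+p}$. Lemma \ref{lemma_gauge}(ii) and Lemma \ref{lemma_laplace} give
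\[
h_0\leq\frac{|\Delta|\,w(o_j)}{I(\Delta)}\leq\frac{n^{-p}}{S_p(\Delta)}\leq(2p)^{nN}n^{-p}\leq\frac12
\]
for large $p$. Then $\beta\geq1/(2n^2)$ by \eqref{eq_beta}, and $(s+1)\eta\leq3np\eta\leq1/(4n^2)\leq\beta/2$. As $K\neq\Delta$, Proposition \ref{prop_finite} yields $S_p(K)<S_p(\Delta)$.

Now suppose that $p\eta\geq a$. By Lemma \ref{lemma_gauge}(i), we have $S_p(K)/S_p(\Delta)\leq e^{sG}I(K)/I(\Delta)$. Moreover, $sG\leq2np\eta_1=bp/2$. Lemmas \ref{lemma_laplace} and \ref{lemma_probability} now give
\[
\frac{S_p(K)}{S_p(\Delta)}\leq e^{-c_0a/2}+(2p)^{nN}e^{-bp/2},
\]
which is less than $1$ for large $p$.
\end{proof}

For bodies far from a simplex we use Macbeath's theorem \cite{mac51}: the space of affine equivalence classes of convex bodies in $\R^n$ is compact.

\begin{proof}[Proof of Theorem \ref{thm_global}]
By Lemma \ref{lemma_position} and Lemma \ref{lemma_gauge}(iii), there is a $\delta_1>0$ such that every $K$ with $0<\delta(K)\leq\delta_1$ has an affine image that is centrally inscribed in $\Delta$ with $0<\eta\leq\eta_1$. These bodies are covered by Proposition \ref{prop_uniform}.

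Let $\kappa(K)$ be the largest value of $|T|/|K|$ over all simplices $T\subset K$. This is a continuous affine invariant, and it equals $1$ only for simplices. By compactness, there is a $\kappa_1<1$ with $\kappa(K)\leq\kappa_1$ whenever $\delta(K)\geq\delta_1$. For all such $K$ and all large $p$, Lemma \ref{lemma_laplace} gives
\[
S_p(K)\leq\kappa_1^p<(2p)^{-nN}\leq S_p(\Delta).\qedhere
\]
\end{proof}

\section{Moments of order close to two and symmetric bodies}\label{sect_applications}

We end with two applications related to the isotropic constant. The first one relies on the main result of \cite{oai26}: every convex body $K\subset\R^n$ satisfies $L_K\leq L_\Delta$, with equality only for simplices.

\begin{proof}[Proof of Corollary \ref{cor_open}]
Suppose that simplices are the only maximizers of $S_{m,p^*}$. Let $\delta_0$ be given by Theorem \ref{thm_local} for $p_1=p^*+1$. The function $(p,K)\mapsto S_{m,p}(K)/S_{m,p}(\Delta)$ is continuous. For $p=p^*$, it is less than $1$ on the compact set of classes with $\delta(K)\geq\delta_0$. This remains true for all $p\geq1$ close to $p^*$. The bodies with $0<\delta(K)\leq\delta_0$ are covered by Theorem \ref{thm_local}. This proves openness.

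For $m=n+1$, the set contains $2$ by \eqref{eq_isotropic} and \cite{oai26}, and it contains a half-line by Theorem \ref{thm_global}.
\end{proof}

The second application concerns the symmetric version of Sylvester's problem, which Meckes \cite{mec05} solved in the plane. For $K=-K$ and $m\geq n$, define $S^{\pm}_{m,p}(K)$ as in \eqref{eq_S}, with $\conv\{\pm x_1,\dots,\pm x_m\}$ in place of the convex hull. Let $\delta^\pm(K)=1-|K|/|Q|$, where $Q$ is an origin-symmetric parallelotope of minimal volume containing $K$.

\begin{theorem}\label{thm_cube}
Let $m\geq n$ and $p\geq1$. There are $c,\delta_0>0$ such that
\[
S^\pm_{m,p}(K)\leq e^{-c\,\delta^\pm(K)}\,S^\pm_{m,p}([-1,1]^n)
\]
for all origin-symmetric convex bodies $K$ with $\delta^\pm(K)\leq\delta_0$. In particular, up to linear maps, the cube is a strict local maximizer of the isotropic constant among origin-symmetric convex bodies.
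\end{theorem}

\begin{proof}
Both $S^\pm_{m,p}$ and $\delta^\pm$ are linear invariants, and Lemmas \ref{lemma_position} and \ref{lemma_beta} include setting (B). So the proof of Theorem \ref{thm_local} applies with $P=[-1,1]^n$.

For the last claim, recall that $|\conv\{\pm x_1,\dots,\pm x_n\}|=\frac{2^n}{n!}|\det(x_1,\dots,x_n)|$. For independent uniform points in $K$, the squared determinant has mean $n!\det\Cov(K)$. Hence $S^\pm_{n,2}(K)=\frac{4^n}{n!}L_K^{2n}$.
\end{proof}

\begin{remark}
In the symmetric setting, local and global maximizers can differ. As $p\to\infty$, the quantity $S^\pm_{n,p}(K)^{1/p}$ tends to the largest proportion of $K$ that an inscribed origin-symmetric cross-polytope can cover. This limit is $1$ for the cross-polytope, and it is less than $1$ for the cube if $n\geq3$. For large $p$, the cube is then a strict local maximizer of $S^\pm_{n,p}$ but not a global one.
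\end{remark}

\end{document}
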